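\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{xcor}{Corollary}
\newtheorem*{conj}{Conjecture A}
\newtheorem*{prob}{Problem A}
\theoremstyle{definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}
\def\cP{\mathcal P}\def\cV{\mathcal V}\def\cL{\mathcal L}\def\cE{\mathcal E}
\def\cJ{\mathcal J}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\Ad{{\rm Ad}}\def\wh{{\rm wh}}\def\re{{\rm Re}\,}

\begin{document}
\title[Xue's conjecture]{Xue's conjecture on Fourier-Jacobi periods of symplectic and metaplectic groups in arbitrary corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ and $m$ be arbitrary positive integers. For tempered cuspidal representations of $Sp_{2n}$ and $Mp_{2m}$ over a number field, we express the squared absolute value of the Fourier-Jacobi period in terms of the central Rankin-Selberg $L$-value, the two adjoint $L$-values at $1$, and local integrals of matrix coefficients. This proves the refined Gan-Gross-Prasad conjecture formulated by Xue, with its exact constant, in every corank and whichever group is the larger.
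\end{abstract}
\maketitle

\section{Introduction}

Katsurada and Kawamura \cite{KK} computed the Petersson norm of the Duke-Imamo{\=g}lu-Ikeda lift. Their proof passes through the first Fourier-Jacobi coefficient of the lift, which is an eigenform of half-integral weight. For a general eigenform this coefficient has many eigencomponents, and one is led to the following problem.

\begin{prob}
Let $\varphi$ be a cuspidal eigenform of integral or half-integral weight and of any degree, and let $\xi$ be an eigencomponent of a Fourier-Jacobi coefficient of $\varphi$. Express $\langle\varphi,\varphi\rangle/\langle\xi,\xi\rangle$ by $L$-values.
\end{prob}

Gan, Gross and Prasad \cite{GGP} predicted when $\xi$ is non-zero. Xue \cite{X} conjectured an exact formula for all tempered cuspidal representations of $Sp_{2n}\times Mp_{2m}$. The formula is known for $n=m=1$ (Qiu \cite{Q}) and in an endoscopic case with $(n,m)=(2,1)$ \cite{X}. Paul, Pitale, Saha and Schmidt \cite{PPSS} made the conjecture explicit for Siegel modular forms of degree two. When one group is trivial, it becomes the Whittaker formula treated in \cite{LM,LMM}. In general rank, a non-zero period is known to force a non-zero central value \cite{GJR,Y,Ha}. The unitary analogue was proved by Boisseau, Lu and Xue \cite{BLX} with a relative trace formula.

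We prove Xue's conjecture for all $n,m\ge1$ (Theorem 2.1), and thereby solve Problem A for tempered forms. The lifts studied in \cite{KK} are not tempered, so our theorem complements the result there and does not contain it.

The method is as follows. The central value occurs in the constant term of a residual Eisenstein series. By the Rankin-Selberg method, the square of the period occurs in a Fourier-Jacobi coefficient of the same residue. So it suffices to compute that coefficient from the constant term. In Section 3 we formulate this as two theorems and deduce the conjecture from them. In Section 4 we prove the first theorem, by taking two successive Fourier-Jacobi coefficients of a larger residue. In Sections 5 and 6 we prove the second, which identifies the resulting local factor through the Plancherel formula.

Several ideas come from earlier work. Composing two descents and returning to a constant term by root exchange is due to Ginzburg, Rallis and Soudry \cite{GRS2}; see also \cite{GJS}. Lapid and Mao \cite{LM} first drew an exact period formula from it. Descents twisted by a cusp form were developed by Jiang and Zhang \cite{JZ}. Limits of gamma factors against the Plancherel measure were used by Beuzart-Plessis \cite{B2,B3}, and at archimedean places in \cite{LMM}. We also use a device of Soudry \cite{So} and the argument of Burger and Sarnak \cite{BS}.

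\medskip\noindent{\bf Notation.}
Let $F$ be a number field and $\psi$ a non-trivial character of ${\bf A}/F$. For a symplectic space $V$, let $G(V)$ be its metaplectic group. A representation of $G(V)$ either is genuine or comes from $Sp(V)$. We identify $\mathfrak{sp}(V)$ with ${\rm Sym}^2V$. For subspaces $A,B$ of $V$, we write $AB$ both for the span of the products and for the corresponding unipotent elements. The stabilizer $P(\Lambda)$ of an isotropic subspace $\Lambda$ has unipotent radical $U(\Lambda)=\Lambda\Lambda^\perp$.

Adelic quotients $[X]$ carry Tamagawa measures. We fix a sufficiently large finite set $S$ of places, containing those above $2$ and $\infty$. The group $X_S=X(F_S)$ carries the measure given by a Chevalley form and the $\psi$-self-dual measures. Vectors are unramified outside $S$ unless we say otherwise. At archimedean places, representations are smooth of moderate growth, tensor products are completed, and linear forms are continuous.

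\section{Xue's conjecture on Fourier-Jacobi periods}

Let $e=(e_1,\dots,e_\ell)$ be a basis of an isotropic subspace $Y$, and put $Y_i=\langle e_1,\dots,e_i\rangle$ and $U_e=\sum_iY_iY_i^\perp$. Let $\nu_e$ be the usual representation of $U_e\rtimes G(Y^\perp/Y)$. It is the Weil representation on the Heisenberg quotient of $U_e$, multiplied by $\psi$ on each $e_ie_{i+1}^*$. For $\ell=0$ it is the Weil representation itself. It is realized by theta series $\theta_\Phi$, and has the $L^2$ inner product of Schwartz functions.

Let $W$ be a symplectic space of dimension $2w\ge2$, and let $k\ge0$. Let $G$ be the group of the sum of $W$ and $k$ hyperbolic planes. Let $H\subset G$ and $\nu$ be the group and representation above for $\ell=k$. Let $\pi_1$ and $\pi_2$ be irreducible cuspidal representations of $G$ and $G(W)$, tempered at every place. There are two cases.
\begin{enumerate}
\item[(I)] Only $\pi_2$ is genuine. We use Weil representations for $\psi^{-1}$, and put $\kappa=2$.
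\item[(II)] Only $\pi_1$ is genuine. We use Weil representations for $\psi$, and put $\kappa=1$.
\end{enumerate}
Parameters and parabolic induction for genuine representations are taken with respect to $\psi$.

The transfer $\rho_i$ of $\pi_i$ to $GL_{N_i}$ is an isobaric sum of $r_i$ distinct cuspidal representations. It is symplectic if $\pi_i$ is genuine, and orthogonal otherwise. We put $(\Ad,R)=({\rm Sym}^2,\wedge^2)$ for a symplectic parameter and $(\Ad,R)=(\wedge^2,{\rm Sym}^2)$ for an orthogonal one. Put
$$\cL=L^S(\tfrac12,\rho_1\times\rho_2),\qquad \cL_i=L^S(1,\rho_i,\Ad),\qquad \Delta=\prod_{j=w+1}^{w+k}\zeta_F^S(2j).$$
We have $\cL_i>0$, and $\cL\ge0$ by \cite{La}.

We regard $\eta=\xi\otimes\Phi\in\cV=\pi_2\otimes\nu$ as the function $\xi\theta_\Phi$ on $[H]$, and define
$$\cP(\varphi,\eta)=\int_{[H]}\varphi\,\overline\eta,\qquad
\alpha(\varphi,\eta;\varphi',\eta')=\int_{H_S}\langle h\varphi,\varphi'\rangle\overline{\langle h\eta,\eta'\rangle}\,dh .$$
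For $k\ge2$ the second integral is regularized as in \cite{X}.

\begin{conj}
For $\varphi\in\pi_1$ and $\eta\in\cV$ we have
$$|\cP(\varphi,\eta)|^2=2^{1-r_1-r_2}\,\frac{\Delta\,\cL}{\cL_1\cL_2}\,\alpha(\varphi,\eta;\varphi,\eta).$$
\end{conj}

\begin{xrem}
One often rescales $dh$ so that, with volume one on the integral points outside $S$, it gives the Tamagawa measure. Then $\Delta$ is replaced by $\prod_{j=1}^{w+k}\zeta_F^S(2j)$.
\end{xrem}

\begin{thm}
Conjecture A is true for all $w\ge1$ and $k\ge0$, in both cases.
\end{thm}

\begin{xcor}
The period $\cP$ is non-zero if and only if $\cL\ne0$ and $\alpha\neq0$. Let $\xi\ne0$ be the projection to $\pi_2$ of the Fourier-Jacobi coefficient of $\varphi$ against $\overline{\theta_\Phi}$, and put $\eta=\xi\otimes\Phi$. Then
$$\frac{\langle\varphi,\varphi\rangle}{\langle\xi,\xi\rangle}=\frac{2^{r_1+r_2-1}\cL_1\cL_2}{\Delta\,\cL\,\alpha^\circ},\qquad
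\alpha^\circ=\frac{\alpha(\varphi,\eta;\varphi,\eta)}{\langle\varphi,\varphi\rangle\langle\xi,\xi\rangle},$$
and $\alpha^\circ$ depends only on the local vectors.
\end{xcor}

Indeed, in this situation $\cP(\varphi,\eta)=\langle\xi,\xi\rangle$.

Besides the general theory of Eisenstein series \cite{MW}, we use the following known results.

\smallskip\noindent{\bf (R1)} The discrete spectra of $Sp$ and $Mp$ are given by the multiplicity formulas of \cite{A,GI,Li}; see \cite{AG,HD} for the completion of \cite{A}. A discrete representation with generic parameter is cuspidal, has multiplicity one, and lies in the local $L$-packets of that parameter. The factor $\gamma(s,\pi\times\rho,\psi)$, defined by Langlands parameters, is multiplicative for subquotients of induced representations.

\smallskip\noindent{\bf (R2)} A local Arthur packet contains the associated $L$-packet with multiplicity one, and the characters of these members are the pulled-back ones. All other members have strictly smaller Langlands exponent. See \cite[Proposition 7.4.1]{A} with its proof, \cite{Mo} and \cite{Li}. (The character identities expand the packet in standard modules, and those outside the associated $L$-parameter have smaller exponent.)

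\smallskip\noindent{\bf (R3)} The Plancherel formula of $G(F_v)$ is $h(1)=\int\sum_{\pi\in\Pi_\phi}{\rm tr}\,\pi(h)\,d\mu(\phi)$. In coordinates $|\det|^{it_1},\dots,|\det|^{it_j}$ on the general linear factors of a Levi subgroup,
$$d\mu(\phi)=\frac{c_v}{|S_\phi|}\lim_{s\to0}\bigl|s^{-j}\gamma(s,\Ad\circ\phi,\psi)\bigr|\,\frac{dt}{(2\pi)^j}.$$
Here $S_\phi$ is the component group of the centralizer in the dual group. The constant $c_v$ is $1$ for $Sp$ and a fixed power of $|2|_v$ for $Mp$, so $\prod_{v\in S}c_v=1$. See \cite{HII,B3} for $Sp$ and \cite{ILM,GS} for $Mp$.

\smallskip\noindent{\bf (R4)} Local Fourier-Jacobi functionals on irreducible representations are unique up to scalars \cite{GGP,Su,SZ,LS}. The form $\alpha$ is positive semi-definite \cite{X}. The estimates of \cite[\S3]{X} use only the weak inequality for $\langle h\varphi,\varphi'\rangle$. Hence, as in \cite[\S7.1]{B1}, the regularized integral is continuous on Harish-Chandra's weak Schwartz space of $G_S$.

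\smallskip\noindent{\bf (R5)} The local Gan-Gross-Prasad conjecture holds at finite places \cite{At}. We need only one consequence: for $v\notin S$, some supercuspidal representation of $G(F_v)$ has a non-zero functional against $\pi_{2,v}$. In Case I the packet of $\pi_{2,v}$ is a singleton, so any packet of supercuspidals contains such a representation. In Case II take an irreducible symplectic parameter of the Weil group of depth zero. Its conductor is even, so its root number is unchanged by the unramified quadratic twist. The recipe then selects the spherical member of the packet of $\pi_{2,v}$.

\section{Rankin-Selberg integrals of Fourier-Jacobi coefficients of Eisenstein series}

Put $N=N_1+N_2$, $\ell_1=N_1-k$ and $\ell_2=N_2+k$. Then $2\ell_1=N+1$ in Case I, and $2\ell_1=N-1$ in Case II. Adjoin to $W$ hyperbolic pairs $e_i,e_i^*$ $(i\le\ell_1)$ and $b_j,b_j^*$ $(j\le\ell_2)$. Put
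$$Y=\langle e_1,\dots,e_{\ell_1}\rangle,\quad Z=\langle b_1,\dots,b_{N_2}\rangle,\quad Z'=\langle b_{N_2+1},\dots,b_{\ell_2}\rangle,\quad B=Z+Z'.$$
Let $G,G_1,G_2,G_3$ be the groups obtained by adjoining to $W$ the spaces $Z'$, $B$, $Z'+Y$, $B+Y$ respectively, together with their duals.

For an automorphic form $E$ on $G_2$ or $G_3$, put
$$D(E,\Phi)(g)=\int_{[U_e]}E(ug)\theta_\Phi(ug)\,du\qquad(\Phi\in\nu_e).$$
This is a function on $G$ or $G_1$ respectively. For $E$ on $G_1$, put $Q(E,\eta)=\int_{[U_bG(W)]}E\overline\eta$, where $\eta$ is extended by means of $\nu_b$. We use the mixed model of $\nu_e$, in which $\Phi$ is a function on $Z'^*$ or $B^*$ with values in the Weil representation of $W$. We put $x_0=b_{\ell_2}^*$, and omit the variable if the space is zero.

\subsection{Jacquet integrals}
The next two lemmas hold for any isotropic basis $e$ of length $\ell\ge1$. The group $U^\circ=\sum_{i<\ell}Y_iY_i^\perp+Fe_\ell^2$ acts on $\nu_e$ by a character $\psi^\circ$. We call an isotropic subspace $\Lambda$ \emph{negligible} if $\psi^\circ$ is non-trivial on $U^\circ\cap U(\Lambda)$.

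\begin{lem}
{\rm (1)} If $\Lambda$ is not negligible, it is $U_e$-conjugate to $\Lambda'\oplus\langle e_1^*,\dots,e_{\ell-j}^*\rangle$, with $0\le j\le\ell$ and $\Lambda'\subset(Y+Y^*)^\perp$.

{\rm (2)} Let $(Y+Y^*)^\perp=W\oplus C\oplus C^*$ and $\Lambda_0=C+Y^*$. Every boundary point of the orbit $U^\circ\Lambda_0$ is negligible.
\end{lem}

\begin{proof}
(1) Suppose that $y\in\Lambda^\perp$ lies in $Y_i\setminus Y_{i-1}$ with $i<\ell$, and that $e_{i+1}\notin\Lambda^\perp+Y_i$. Then some $l\in\Lambda\cap Y_i^\perp$ pairs non-trivially with $e_{i+1}$, and the element $yl$ shows that $\Lambda$ is negligible. So $\Lambda^\perp\cap Y_i$ jumps exactly at the last $j$ indices, for some $j$.

Suppose that $\Lambda\cap Y\neq0$, and take $y\in\Lambda$ in $Y_i\setminus Y_{i-1}$ with $i$ maximal. If $i=\ell$, use $y^2$. If $i<\ell$, use $yl$ with $l\in\Lambda^\perp\cap Y_i^\perp$ pairing non-trivially with $e_{i+1}$. In both cases $\Lambda$ is negligible. Hence $\Lambda\cap Y=0$, and the normal form follows.

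(2) The orbit is closed in the set where $\Lambda^\perp\cap Y=0$. So a non-negligible boundary point has $j\ge1$ and $\dim\Lambda'=\dim C+j$. Then $\dim(W\cap\Lambda'^\perp)\le2w-j$ and $\dim(\Lambda^\perp\cap Y_{\ell-1})=j-1$. Thus $\Lambda^\perp\cap(Y_{\ell-1}+W)$ has dimension less than $2w$. But this dimension is at least $2w$ on the orbit, hence on its closure.
\end{proof}

\begin{lem}
Let $f_s$ be an entire section of the representation of $G(\cdot)_S$ induced from $\varrho|\det|^s\otimes\pi_2$ on $P(\Lambda_0)$. Let $\lambda$ be a linear form on $\varrho\otimes\pi_2$ for which
$$\int_{(U^\circ\cap P(\Lambda_0))_S\backslash U_S^\circ}\lambda(f_s(u))\psi^\circ(u)\,du$$
is defined. This integral converges for $\re s\gg0$ and extends to an entire function. If such forms $\lambda_a$ tend pointwise to $\lambda$, the continued integrals converge for every $s$.
\end{lem}

\begin{proof}
We show that, modulo the kernel of the map to twisted $U^\circ$-coinvariants, $f_s$ equals an entire section vanishing to infinite order on the boundary of the orbit. For such a section the integral converges for all $s$, and the last assertion follows from dominated convergence and the Banach-Steinhaus theorem.

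At a finite place, the sections over the boundary have zero coinvariants, by Lemma 3.1(2) and Bernstein's localization principle.

At an archimedean place, divide the boundary into $U^\circ$-stable Nash strata on which $\mathfrak v_\Lambda=\mathfrak u^\circ\cap\Lambda\Lambda^\perp$ has constant dimension. Treat them in turn, starting with the closed ones. On a stratum choose a Nash section $X(\Lambda)=\sum a_i(\Lambda)X_i\in\mathfrak v_\Lambda$ with $d\psi^\circ(X)=\sqrt{-1}$. The operator
$$f\mapsto\sum_i(X_i+d\psi^\circ(X_i))(a_if)$$
takes values in the kernel. On each graded piece of the transversal jets it is $\sqrt{-1}$ plus a nilpotent endomorphism. Indeed, $X(\Lambda)$ acts trivially on the fibre and nilpotently on the conormal space. The remaining term $\sum X_ia_i$ is, up to sign, the trace of ${\rm ad}\,X(\Lambda)$ on $\mathfrak u^\circ/\mathfrak v_\Lambda$, which is zero. So the operator is invertible on jets, and Borel's lemma removes the jet of $f_s$ along the stratum.
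\end{proof}

Let $I(s)$ be the representation of $G_2$ induced from $\rho_1|\det|^s\otimes\pi_2$ on $P=P(Z'+Y^*)$. For $f\in I(s)$ put
$$J(f,\Phi)(g)=\int_{(U_e\cap P)_S\backslash U_{e,S}}f^\wh(ug)\otimes(\nu_e(ug)\Phi)(x_0)\,du\qquad(g\in G_S).$$
Here $\wh$ is the Whittaker coefficient for the flag $b_{N_2+1},\dots,b_{\ell_2},e_{\ell_1}^*,\dots,e_1^*$. Its character is the one for which the integrand is defined and $J$ is an $H_S$-equivariant $\cV$-valued function.

For $\re s\gg0$ the integral converges. The usual bounds for Whittaker functions show that $J$ then has any prescribed finite order of smoothness and of decay on $H_S\backslash G_S$. By Lemma 3.2, $\langle J(f,\Phi)(g),\eta\rangle$ is entire, since the variables outside $U^\circ$ are integrated against a Schwartz function.

Let $\mathcal K\subset\rho_{1,S}$ consist of the vectors whose Kirillov function has compact support modulo the unipotent subgroup. All such functions occur \cite{J,Ke}. We call $(f_s,\Phi)$ \emph{good} if the following hold:
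\begin{itemize}
\item $f_s$ has compact support in the open orbit $P\backslash PU_eG$;
\item its values on $U_eG$ lie in $\mathcal K\otimes\pi_2$, with locally uniform supports;
\item $f_s^\wh$ is independent of $s$ on $U_eG$.
\end{itemize}
The last condition is arranged by multiplying Kirillov functions by $|\det|^{-s}$. For good data, $y=J(f_s,\Phi)$ is independent of $s$. These functions span a dense subspace of $C_c^\infty(H_S\backslash G_S,\cV)$.

For $H_S$-equivariant functions $y,y'$ we define $\langle y,y'\rangle$ by integration over $H_S\backslash G_S$. We put
$$\cP(\varphi,y)=\int_{H_S\backslash G_S}\cP(g\varphi,y(g))\,dg,$$
and extend $\alpha$ in the same way. Summing over an orthonormal basis of $\pi$, we put
$$\cP_\pi(y,y')=\sum_\varphi\cP(\varphi,y')\overline{\cP(\varphi,y)},\qquad\alpha_\pi(y,y')=\sum_\varphi\alpha(\varphi,y';\varphi,y).$$

\subsection{The integrals and their residues}
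Put
$$d_i(s)=L^S(s+1,\rho_1\times\rho_2)L^S(2s+1,\rho_i,R),$$
and write $E(\cdot)$ for Eisenstein series.

\begin{prop}
Let $\re s\gg0$.

{\rm (1)} Let $\varphi$ lie in a cuspidal representation $\pi$ of $G$ with generic parameter $\rho$, of the same type as $\rho_1$. For $f\in I(s)$,
$$\langle D(E(f),\Phi),\varphi\rangle=\frac{L^S(s+\frac12,\rho\times\rho_1)}{\Delta\,d_1(s)}\,\overline{\cP(\varphi,J(f,\Phi))}.$$

{\rm (2)} Let $\pi$ be cuspidal with parameter $\rho_1$. For $f'$ induced to $G_1$ from $\rho_2|\det|^s\otimes\pi$ on $P(Z^*)$,
$$Q(E(f'),\eta)=\frac{L^S(s+\frac12,\rho_2\times\rho_2)}{d_2(s)}\int_{U(Z)_S}\cP(f'^{\,\wh}(u),\nu_b(u)\eta)\,du.$$
\end{prop}

\begin{proof}
These are the integrals of \cite{GJRS}. We give the argument because the $\rho_i$ need not be cuspidal.

Negligible orbits contribute nothing. Consider an orbit of Lemma 3.1(1) with $j\ge1$ and $\Lambda'\ne0$. The group $e_\ell\Lambda'$ lies in $U(\Lambda)$, and integration over it replaces the theta series by its constant term along $\Lambda'$. The integrand is then invariant under $U(\Lambda')$ except for the cusp form, so the orbit contributes zero. Only the open orbit remains, and in (2), with $b$ in place of $e$, it gives the adelic form of the stated integral.

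In (1) with $k\ge1$, expand successively along the columns $Z'e_{\ell_1}$ and $\langle b_{N_2+1},\dots,b_i\rangle b_{i+1}^*$ of the general linear group, for decreasing $i$. Each zero term is invariant under a unipotent radical of $G$, and is killed by $\varphi$. The other terms unfold to $\int_{(H\backslash G)({\bf A})}\overline{\cP(g\varphi,J(g))}\,dg$. The integral points of $H\backslash G$ outside $S$ have volume $\Delta^{-1}$.

By (R4) the integrals factor. For $v\notin S$ we follow the device of \cite{So}. The inducing cusp form is a summand of a representation induced from a tempered unramified $\rho'$ on a Siegel parabolic. The other cusp form is generic at $v$; call its parameter $\sigma$. Realize the Fourier-Jacobi functional as the Rankin-Selberg integral for $\sigma\times\rho'$. By \cite{GRS1,Ka} its unramified value is
$$c(\rho')=L(\tfrac12,\sigma\times\rho')/d(\rho')\neq0.$$
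Here $d(\rho')$ is $L(1,\rho',{\rm Sym}^2)$ for genuine induction, and $L(1,\rho')L(1,\rho',\wedge^2)$ otherwise.

Insert this functional into our local integral, and put $\tau=\rho_{i,v}|\det|^s$. The integration over the root spaces between $\tau$ and $\rho'$ is Jacquet's integral for $\tau\times\rho'$. The remaining variables are those of the Rankin-Selberg integral for $\sigma\times(\tau\times\rho')$. This rearrangement is valid after twisting $\rho'$ by $|\det|^{s'}$ with $\re s\gg\re s'\gg0$, and it extends to $s'=0$ by rationality. So our local factor is
$$\frac{c(\tau\times\rho')}{c(\rho')L(1,\tau\times\rho'^\vee)}=\frac{L(\frac12,\sigma\times\tau)}{L(1,\tau\times\rho')L(1,\tau\times\rho'^\vee)d(\tau)},$$
as asserted.
\end{proof}

Let $M(s):I(s)\to I(-s)$ be the intertwining integral at $S$. The global operator is $L^S(s,\rho_1\times\rho_2)L^S(2s,\rho_1,R)d_1(s)^{-1}M(s)$.

Give each summand of $\rho_1$ its own variable $s_j$. Near the point where all $s_j=\frac12$, the only singularities of $E(f)$ are simple ones along $s_j=\frac12$ \cite[IV.1.11]{MW}. Hence $\lim(s-\frac12)^{r_1}E(f_s)$ exists. It vanishes if $\cL=0$. Otherwise these limits form a square-integrable realization $\cE_2$ of the Langlands quotient. We identify each $E\in\cE_2$ with its constant term, which lies in $M(\frac12)I(\frac12)\subset I(-\frac12)$. In the same way the series in (2) gives a representation $\cE_1(\pi)$ of $G_1$.

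\begin{xcor}
If $\cL=0$, then $\cP=0$. If $\cL\ne0$, then for good data with $J=y$ and for compactly supported $y'$,
\begin{equation}\label{RS}
\cP\bigl(D(M(\tfrac12)f_{1/2},\Phi),y'\bigr)=\frac{2^{r_1}\cL_1}{\Delta\,\cL}\sum_\pi\cP_\pi(y,y'),
\end{equation}
where $\pi$ runs over the cuspidal representations with parameter $\rho_1$.
\end{xcor}

\begin{proof}
If $\cP\ne0$, the right side of Proposition 3.3(1) has a pole of order $r_1$ for some good data, so $\cL\neq0$. For \eqref{RS}, divide by the scalar in the global operator, and note that
$$L^S(s+\tfrac12,\rho_1\times\rho_1)/L^S(2s,\rho_1,R)\longrightarrow2^{r_1}\cL_1\qquad(s\to\tfrac12).$$
By Lemma 4.2 below, $D\cE_2$ is cuspidal with parameter $\rho_1$. So we may sum over orthonormal bases.
\end{proof}

Let $z=-1\in G(F)$, viewed in $G_S$ by the splitting outside $S$. For a parameter $\phi$ of $G_S$ put
$$\Gamma(s,\phi)=\frac{\gamma_S(s+\frac12,\phi\times\rho_1)}{\gamma_S(s,\rho_1\times\rho_2)\,\gamma_S(2s,\rho_1,R)}.$$
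For good data and $\re s\ll0$, put $y_s=J(M(s)f_s,\Phi)$. We prove the next two theorems in Sections 4 and 6.

\begin{thm}
Suppose that $\cL\ne0$. For $E\in\cE_2$,
$$\cP(D(E,\Phi),\eta)=\frac{2^{-r_2}\kappa^{-|S|}}{\cL_2}\bigl\langle J(E,\Phi)(1)+J(E,\Phi)(z),\eta\bigr\rangle.$$
\end{thm}

\begin{thm}
For $\pi$ in the packet $\Pi$ of $\rho_{1,S}$, the form
$$\beta_\pi(y')=\Gamma(s,\rho_{1,S})^{-1}\alpha_\pi(y_s,y')$$
is independent of $s$. If $\alpha_\pi\ne0$, then $\beta_\pi\neq0$ for some good data. Moreover there is a constant $\epsilon$ of absolute value one such that
$$\langle J(M(\tfrac12)f_{1/2},\Phi),y'\rangle=\epsilon\,\kappa^{|S|}\sum_{\pi\in\Pi}\beta_\pi(y').$$
\end{thm}

\begin{thm}
Theorems 3.4 and 3.5 imply Conjecture A.
\end{thm}

\begin{proof}
By the corollary we may assume that $\cL\ne0$. Evaluate the left side of \eqref{RS} by the two theorems. As forms in $y'$, the terms belonging to inequivalent $\pi$ are linearly independent. Since $z$ acts trivially on $\pi_1$, we obtain
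$$\cP_{\pi_1}(y,y')=\epsilon\,2^{1-r_1-r_2}\frac{\Delta\,\cL}{\cL_1\cL_2}\,\beta_{\pi_1}(y').$$
If $\alpha=0$, this gives $\cP=0$, as required.

If $\alpha\ne0$, it gives $\cP\neq0$, so $\alpha$ is a multiple of $\cP\otimes\overline\cP$ by (R4). Proposition 3.3(1) and the functional equations of the Eisenstein series and of the $L$-functions give
$$\cP_{\pi_1}(y_s,y')=\Gamma(s,\rho_{1,S})\cP_{\pi_1}(y,y').$$
Therefore $\beta_{\pi_1}(y')=\alpha_{\pi_1}(y,y')$. This is Conjecture A up to the factor $\epsilon$, and positivity forces $\epsilon=1$.
\end{proof}

\section{Reduction to local computations}

In this section we assume that $\cL\neq0$ and prove Theorem 3.4.

We use root exchange in the following form \cite[\S7.1]{GRS2}. Let $V,V'$ be unipotent groups with characters that agree on $V\cap V'$. Suppose that $V\cap V'$ is normal in $VV'$, with abelian quotient and invariant character. Suppose also that the commutator pairs $V/(V\cap V')$ and $V'/(V\cap V')$ perfectly. Then the Fourier coefficient along $V$ is the integral over $(V\cap V')\backslash V$ of the translates of the coefficient along $V'$. Locally, this integral converges absolutely and uniformly in holomorphic families, and it is a bijection between the spaces of equivariant linear forms. Unramified places contribute $1$.

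\subsection{A residual representation of $G_3$}
Take the Eisenstein series induced from $\rho_2|\det|^s\otimes\rho_1|\det|^{s'}\otimes\pi_2$, with one variable for each cuspidal summand. Let $\cE_3$ be its multi-residue at $(s,s')=(1,\frac12)$. There is one singular hyperplane for each variable. Only Weyl elements that change all signs contribute to the constant terms, and the longest one contributes non-trivially because $\cL\ne0$. So $\cE_3$ is non-zero and square-integrable, with parameter $\rho_2[3]\boxplus\rho_1[2]$.

A constant term of $\cE_3$ along a maximal parabolic is a sum over subsums $\rho_i'$ of $\rho_i$. The corresponding term lies in the tensor product of $\rho_1'|\det|^{-1/2}\times\rho_2'|\det|^{-1}$ with the residue formed from the remaining summands.

\begin{lem}
{\rm (1)} Let $\mathfrak g=\bigoplus\mathfrak g_i$ be a rational grading, and let $X\in\mathfrak g_{-2}$ satisfy ${\rm rank}\,X^N\ge\kappa$. Then the coefficient along $\mathfrak g_{\ge2}$ with character $X$ vanishes on $\cE_3$. The same holds for $\cE_2$.

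{\rm (2)} $D$ kills the terms above with $\rho_1'\ne0$.

{\rm (3)} $D\cE_3$ and $D\cE_2$ have the Hecke eigenvalues of $\rho_1\boxplus\rho_2[2]$ and of $\rho_1$.

{\rm (4)} In Case I, the coefficient of $\cE_3$ along $U^\circ$ vanishes if the character on $e_{\ell_1}^2$ is multiplied by a non-square.
\end{lem}

\begin{proof}
For $v\notin S$, the representation $\cE_{3,v}$ is the spherical constituent of
$$\chi_1({\det}_3)\times\dots\times\chi_w({\det}_3)\times\chi'_1({\det}_2)\times\dots\times\chi'_{w+k}({\det}_2)\rtimes\sigma_0.$$
Here $\sigma_0$ is the even Weil representation of $Mp_2$ in Case I, and the trivial representation of $SL_2$ in Case II. So $\cE_{3,v}$ is a subquotient of a representation induced from a character of the stabilizer of a flag. In Case I the flag has $N+1$ steps, one of them of dimension one. In Case II it has $N$ steps. Elements of the nilradical therefore satisfy ${\rm rank}\,X^N<\kappa$.

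By Bruhat theory, the twisted Jacquet module vanishes unless $X+\mathfrak g_{>-2}$ meets a conjugate of this nilradical. Contracting by the grading gives (1). For $\cE_2$ replace $\det_3$ by $\det_1$.

For (2), take a place where the central characters of all summands are trivial. The flag then has at most $2\ell_1-1$ steps, whereas the nilpotent element defining $D$ has a Jordan block of size $2\ell_1$.

For (3) and (4), apply Lemma 3.1(1) to $\chi(\det_m)\rtimes\Sigma$; compare \cite[Theorem 6.1]{GRS2}. Since $\chi(\det_m)$ is a character, only $\ell-j\le1$ contributes. The case $j=\ell$ involves the Fourier-Jacobi module of $\Sigma$ of length $\ell$, which is zero by the count in (2). The other case gives $\chi(\det_{m-1})$ induced with the module of $\Sigma$ of length $\ell-1$. Thus each block shrinks by one. In Case I we end with the Whittaker module of $\sigma_0$, which is non-zero for one square class only. In Case II we end with the Weil representation of $Mp_2$.
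\end{proof}

\begin{lem}
Let $C$ be an isotropic subspace of the space of $G_1$. For $E\in\cE_3$, the constant term along $P(C)$ is
\begin{equation}\label{tower}
D(E,\Phi)_C=\int_{(YC^*)_S}D\bigl((rE)_C,(\nu_e(r)\Phi)(0)\bigr)\,dr .
\end{equation}
The space $D\cE_2$ is cuspidal with parameter $\rho_1$. The space $D\cE_3$ lies in the discrete spectrum with parameter $\rho_1\boxplus\rho_2[2]$.
\end{lem}

\begin{proof}
Unfold the theta series along $e_{\ell_1}C^*$. Exchange $e_iC^*$ for $e_{i+1}^*C$, for $i=\ell_1-1,\dots,1$. Then expand along $e_1^*C$. A non-trivial character gives a Jordan block of size $2\ell_1+2$, so its term vanishes by Lemma 4.1(1). This proves \eqref{tower}, and the same proof applies to $\cE_2$.

By Lemma 4.1(2), $D\cE_2$ is cuspidal. Likewise, the cuspidal components of $D\cE_3$ consist of summands of $\rho_2|\det|^{-1/2}$ and of cusp forms. By Lemma 4.1(3) and (R1), these lie in finitely many irreducible representations. An ideal of finite codimension in the centre of the enveloping algebra kills all these components, hence kills $D\cE_3$. So $D\cE_3$ consists of automorphic forms. They are square-integrable because their exponents are negative.
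\end{proof}

\subsection{Two successive Fourier-Jacobi coefficients}
Put $\Lambda=B+Y^*$. The constant term of $E\in\cE_3$ along $P(\Lambda)$ takes values in $\varrho\otimes\pi_2$, where $\varrho$ is the space of Eisenstein series on $GL_N$ induced from $\rho_1|\det|^{-1/2}\otimes\rho_2|\det|^{-1}$. Let $\lambda(E)\in\pi_2$ be its Whittaker coefficient for the flag $b_1,\dots,b_{\ell_2},e_{\ell_1}^*,\dots,e_1^*$. In the sense of Lemma 3.2, put
$$\cJ(E,\Phi)=\int_{(U_e\cap P(\Lambda))_S\backslash U_{e,S}}\bigl\langle\lambda(uE)\otimes(\nu_e(u)\Phi)(x_0),\eta\bigr\rangle\,du .$$
Let $z_1=-1\in G_1(F)$.

\begin{prop}
$Q(D(E,\Phi),\eta)=\kappa^{-|S|}\bigl(\cJ(E,\Phi)+\cJ(z_1E,z_1\Phi)\bigr)$.
\end{prop}

\begin{proof}
Write $\ell=\ell_1$ and $(u_1,\dots,u_N)=(e_1,\dots,e_\ell,b_{\ell_2}^*,\dots,b_1^*)$. The dual vectors $u_i^*$ span $\Lambda$. For $0\le c\le c_0=N+\ell-1$ put $c'=\min(c,2\ell)$. Let $V_c$ be the group generated by
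\begin{align*}
&u_iu_j^*&&(i<j),\\
&u_iu_j&&(i\le j,\ i+j\le c,\ \text{and } i<\ell\text{ or }j=\ell),\\
&u_i^*u_j^*&&(i\le j,\ \text{and } i+j\ge c+2\text{ or }i>\ell),\\
&u_iW&&(2i<c'),\\
&u_i^*W&&(2i\ge c'+2).
\end{align*}
These groups are normalized by $G(W)$. All coefficients below are paired with $\xi$ over $[G(W)]$, where $\eta=\xi\otimes\Phi'$.

\smallskip\emph{Step 1: unfolding.} The group $V_{c_0}$ is $U=U_eU_b$ with $e_\ell(W+B^*)$ omitted. Poisson summation gives
$$\theta_\Phi(u)\overline{\theta_{\Phi'}(u)}=\sum_{\gamma\in V_{c_0}(F)\backslash U(F)}\bigl\langle(\nu_e(\gamma u)\Phi)(x_0),\nu_b(\gamma u)\Phi'\bigr\rangle .$$
So the left side of the proposition is the integral, against this kernel, of the translates of a coefficient of $E$ along $V_{c_0}$. Its character is non-trivial exactly on the $u_iu_{i+1}^*$ and on $u_\ell^2$. We give each $V_c$ the character with the same values on those of these roots that it contains. The coefficient along $V_0$ is $\lambda$.

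\smallskip\emph{Step 2: exchanges.} To pass from $V_c$ to $V_{c-1}$, we drop roots $u_iu_j$ with $i+j=c$ and gain roots $u_i^*u_j^*$ with $i+j=c+1$. The commutator pairs $u_iu_j$ with $u_{i+1}^*u_j^*$ and $u_i^*u_{j+1}^*$, so its matrix is bidiagonal. Counting roots shows that the pairing is perfect, with two exceptions.
\begin{itemize}
\item For odd $c\le N$, it has a kernel line $A_c$ among the gained roots.
\item In Case I with $c=N+1$, it has a kernel line $A^-$ among the dropped roots.
\end{itemize}
Each kernel has a non-zero component on every root concerned. For odd $c$ with $1<c<2\ell$, we then also exchange $u_{(c-1)/2}W$ for $u_{(c+1)/2}^*W$.

For odd $c\le N-2$, expand along $A_c$ before exchanging. A non-trivial character can be placed on $(u_{(c+1)/2}^*)^2$. The resulting nilpotent element is homogeneous when $u_i$ has weight $c-2i$, and it has a Jordan block of size $2N-c+1\ge N+3$. So the term vanishes by Lemma 4.1(1). At $c=1$ we finally expand along $u_1^*W$. A non-trivial character has ${\rm rank}\,X^N\ge2$, and again contributes nothing. It remains to treat $A_N$ and $A^-$.

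\smallskip\emph{Step 3: Case I.} Give $u_i$ the weight $N+1-2i$, so that $V_N=\exp\mathfrak g_{\ge2}$. The lines $A_N$ and $A^-$ generate an $SL_2$ that fixes the grading and the character. So the coefficient along $V_N$ defines a genuine automorphic function $\Psi$ on $Mp_2$. We need its Whittaker coefficient along $A^-$, and Step 2 expresses its constant term along $A_N$ through $\lambda$.

The torus acts on that constant term with exponent
$$\frac{N(N+2w+1)}2-\Bigl(N_2+\frac{N_1}2\Bigr)-\frac{N^2-1}2-(N-1)w=\frac12 ,$$
where the last two terms are the Jacobian of the exchanged roots. Hence $\Psi$ lies in the discrete spectrum. By Lemma 4.1(4) and the exchanges, its non-constant Fourier coefficients lie in one square class. So $\Psi$ is a theta series \cite{GP}.

At each place, $-1\in SL_2$ is the product of $-1\in G_3$ and $-1\in G(W)$. So it acts on all the functions $\Psi$ by the same scalar. Some $\Psi$ has a non-zero constant term, because $\lambda\neq0$. Therefore every $\Psi$ comes from a Schwartz function $h$ that is even at every place.

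Use the model in which $A^-$ acts by $\psi(tx^2)$. The Whittaker coefficient of $\Psi$ is $2h(1)$, and its constant term along $A_N$ is $\int h$. The Jacquet integral at $S$ of this constant term is
$$\int_{F_S}\int_{F_S}h(x)\psi(t(x^2-1))\,dx\,dt=2^{|S|}h(1),$$
since $|2|_S=1$. So the Whittaker coefficient is $2^{1-|S|}$ times the Jacquet integral.

We have now written the left side as $2^{1-|S|}$ times an iterated integral of $\lambda$, over exactly the variables of $\cJ$. Replace $\varrho$ by $\varrho|\det|^s$ in this iterated integral. Each step is entire in $s$, and for $\re s\gg0$ Fubini's theorem identifies the whole with $\cJ$. Hence the left side is $2^{1-|S|}\cJ(E,\Phi)$. It is unchanged by $z_1$, and the assertion follows.

\smallskip\emph{Step 4: Case II.} Expand along $A_N$ and exchange. The terms are coefficients along $V_{N-1}$ with characters $X_x$, where $x\in F$ is the value on $e_1^*b_1$. Following the three paths of length $N$ from $b_1$ to $b_1^*$, we find
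$$X_x^Nb_1=(c_1x+c_2x^2)b_1^*,\qquad c_1c_2\ne0.$$
By Lemma 4.1(1) only two terms survive. The term $x=0$ gives $\cJ(E,\Phi)$, by Step 2 and the argument at the end of Step 3.

The element $z_1$ preserves the left side. It replaces $x_0$ by $-x_0$, which is only another choice of base point and polarization in Step 1. It acts by $-1$ on $A_N\subset\sum_iFe_i^*b_i$. So it permutes the terms by a reflection of the $x$-line, and it interchanges the two roots of $c_1x+c_2x^2$. The second term is therefore $\cJ(z_1E,z_1\Phi)$.
\end{proof}

\subsection{Proof of Theorem 3.4}
Let $a\in(F_S^\times)^2$ act as a scalar on $Z$, and put $\chi(a)=\delta_{P(Z)}^{1/2}(a)|\det a|^{-1/2}$, with the modulus taken in $G_1$. For $E'\in D\cE_3$ we compute
$$\cB(E')=\lim_{a\to0}\chi(a)^{-1}Q(aE',\eta)$$
in two ways. For $E\in\cE_3$, let $E^\flat\in\cE_2$ be the Whittaker coefficient on $GL(Z)$ of the term $\rho_2|\det|^{-1}\otimes\cE_2$ of $E_Z$. For a $U_e$-invariant form $m$ on $\cE_2\otimes\nu_e$, put
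$$m^\sharp(E,\Phi)=\int_{(YZ^*)_S}m\bigl((rE)^\flat,(\nu_e(r)\Phi)(0)\bigr)\,dr .$$
This is a succession of root exchanges, so $m\mapsto m^\sharp$ is injective. We apply it to
$$m_1=\cP(D(\cdot),\eta),\qquad m_2=\langle J(\cdot)(1)+J(\cdot)(z),\eta\rangle .$$

\smallskip\emph{First computation.} In $\cJ(aE,a\Phi)$, move $a$ to the left of $u$. This replaces $\lambda$ by $\lambda\circ a$, and for $k=0$ it replaces $x_0$ by $ax_0$. The Jacobian and the Weil factor convert $\chi$ into the leading exponent of $\varrho$.

The Whittaker coefficient on $\varrho$ is $L^S(\frac32,\rho_1\times\rho_2)^{-1}$ times Jacquet's integral at $S$. That integral converges absolutely, since the $\rho_i$ are tempered and the exponents are in decreasing order. So after normalization its translate by $a$ tends to the intertwining integral. The corresponding term of the constant term is $\cL/L^S(\frac32,\rho_1\times\rho_2)$ times the intertwining integral. Thus the normalized $\lambda(aE)$ tends to $\cL^{-1}(E^\flat)^\wh$.

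Lemma 3.2 allows us to pass to the limit in $\cJ$. We then separate the variables $YZ^*$, by Fubini's theorem for a large twist and analytic continuation. The element $-1\in GL(Z)(F)$ acts trivially on the result. By Proposition 4.3, the limit $\cB$ exists and
\begin{equation}\label{first}
\cB(D(E,\Phi))=\kappa^{-|S|}\cL^{-1}m_2^\sharp(E,\Phi).
\end{equation}

\smallskip\emph{Second computation.} We claim that on $D\cE_3$
\begin{equation}\label{second}
\cB(E')=2^{r_2}\cL_2\cL^{-1}\,\cP\bigl((E'_Z)^\wh,\eta\bigr).
\end{equation}
Both sides are continuous, are invariant under $U(Z)$, and transform by $\chi$. By Lemma 4.2, $D\cE_3$ is a finite sum of irreducible representations. Let $\Xi$ be one on which either side is non-zero.

For $v\in S$, the exponent $\chi$ forces the first $N_2$ Langlands exponents of $\Xi_v$ to have sum at least $N_2/2$. By (R2) they are dominated by $(\frac12,\dots,\frac12,0,\dots,0)$. So equality holds, and $\Xi_v$ lies in the associated $L$-packet. Thus $\Xi$ is the Langlands quotient of $\rho_2|\det|^{1/2}\rtimes\pi$, for some $\pi$ in the global packet of $\rho_1$.

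Since $\cL\ne0$, all root numbers between summands of $\rho_1$ and of $\rho_2$ are $1$. The multiplicity formula for $\Xi$ is therefore the same as that for $\pi$. So $\pi$ is cuspidal and $\Xi$ has multiplicity one. It follows that $\Xi=\cE_1(\pi)$ as spaces of functions.

By Langlands' lemma, the part of the Jacquet module of $\Xi$ with exponent $\chi$ is the one given by the intertwining integral. Sections $f'$ with compact support in $P(Z^*)\backslash P(Z^*)U(Z)$ map onto it. So it suffices to check \eqref{second} for their residues. For such $f'$,
$$\chi(a)^{-1}\int\cP(f'^{\,\wh}(ua),\nu_b(u)\eta)\,du=\int\cP(f'^{\,\wh}(u),\nu_b(aua^{-1})\eta)\,du .$$
This tends to $\cP(\int f'^{\,\wh}(u)\,du,\eta)$. Now \eqref{second} follows from Proposition 3.3(2), with the ratio of $L$-functions computed as for \eqref{RS}.

By \eqref{tower} and Lemma 4.1(2), we have $\cP((D(E,\Phi)_Z)^\wh,\eta)=m_1^\sharp(E,\Phi)$. Comparing \eqref{first} and \eqref{second}, we get $2^{r_2}\cL_2\,m_1=\kappa^{-|S|}m_2$. This is Theorem 3.4. \qed

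\section{Local functional equations and limits of gamma factors}

For a tempered parameter $\phi$ of $G_S$, put $\alpha_\phi=\sum_{\pi\in\Pi_\phi}\alpha_\pi$. Write $y$ and $y'$ as averages over $H_S$ of functions on $G_S$, and apply (R4) to the Plancherel expansion of their convolution. This gives the spectral decomposition
\begin{equation}\label{planch}
\langle y,y'\rangle=\int\alpha_\phi(y,y')\,d\mu(\phi).
\end{equation}
It holds for smooth compactly supported $y'$, and for $y$ with enough smoothness and decay, such as $y_s$. The integrand is continuous in $\phi$ and rapidly decreasing.

\subsection{The functional equation}

\begin{prop}
For every tempered $\phi$ and every $\pi\in\Pi_\phi$, the quotient $\alpha_\pi(y_s,y')/\Gamma(s,\phi)$ is independent of $s$.
\end{prop}

\begin{proof}
We show that the quotient has two incommensurable periods. Choose three places $v_0,v_1,v_2\notin S$.

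At $v_0$, use (R5) to choose $y^{(0)}\ne0$ in a supercuspidal subrepresentation of $C_c^\infty(H\backslash G,\cV)$. At $v_2$, apply to the unramified vector the Hecke operator with Satake transform $\prod_{i\ne j}(1-q_{v_2}^{-1}a_i/a_j)$. This operator kills the non-generic Arthur parameters and is positive on the tempered spectrum. At $v_1$ we take a sequence of vectors, specified below. Tensor a function $y$ at $S$ with these data, evaluate at $1\in[H]$, and sum over $H(F)\backslash G(F)$. The result $\cA_i(y)$ is cuspidal, and only generic parameters occur in it.

We can arrange that, after scaling, $\cA_i$ is bounded uniformly in $i$ on functions of sufficient smoothness and decay, and that
\begin{equation}\label{BS}
\langle\cA_i(y),\cA_i(y')\rangle\longrightarrow\langle y,y'\rangle .
\end{equation}

For $k\ge1$, take at $v_1$ the function supported on $HK_i$ with a fixed value on $K_i$, where the compact open subgroups $K_i$ shrink to $1$. Unfold the inner product. The identity coset gives a multiple of $\langle y,y'\rangle$. Each other coset vanishes for large $i$, and all terms are dominated by those for the first $i$.

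For $k=0$, translate the vector in $\pi_2$ by elements tending to infinity at $v_1$, and take $\Phi_{v_1}$ with support disjoint from its negative. Cusp forms are bounded and theta series are square-integrable. So the Howe-Moore theorem gives \eqref{BS}, as in \cite{BS}.

At a finite place the local integrals are rational in $q_v^{-s}$ and satisfy a functional equation, by (R4) and Bernstein's continuation principle. Apply Proposition 3.3(1) and the global functional equations, with $v_0$ and $v_1$ added to $S$. On each cuspidal representation $\pi$ we obtain
$$\cA_i(y_s)_\pi=\Gamma(s,\pi_S)\,t_0(s)\,t_1(s,\pi)\,\cA_i(y)_\pi .$$
Here $t_j$ is a non-zero rational function of $q_{v_j}^{-s}$, and $t_0$ does not depend on $\pi$. For $s'=s+2\pi\sqrt{-1}/\log q_{v_1}$ we can eliminate $t_1$:
\begin{equation}\label{period}
t_0(s')\Gamma(s',\cdot)\,\cA_i(y_s)=t_0(s)\Gamma(s,\cdot)\,\cA_i(y_{s'}).
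\end{equation}

For generic $s$ with $\re s\ll0$, the function $\Gamma(s,\cdot)$ is continuous on the unitary dual of $G_S$, by multiplicativity. At fixed level it is bounded by a polynomial in the infinitesimal character. After division by a positive element of the centre of the enveloping algebra, it is thus a central multiplier of the group $C^*$-algebra. So \eqref{BS} lets us pass to the limit in \eqref{period}. By \eqref{planch} and continuity, for all $\phi$,
$$t_0(s')\Gamma(s',\phi)\alpha_\phi(y_s,y')=t_0(s)\Gamma(s,\phi)\alpha_\phi(y_{s'},y').$$
The members of the packet can be separated by varying $y'$.

Two choices of $v_1$, of different residue characteristics, now show that our quotient is a constant multiple of $t_0(s)$. Two such choices of $v_0$ then show that it is constant.
\end{proof}

\begin{prop}
If $\alpha_\pi\ne0$, then $\alpha_\pi(y_s,\cdot)\ne0$ for some $s$ and some good data.
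\end{prop}

\begin{proof}
We work at one place. For generic $s$ with $\re s\ll0$, the operator $M(s)$ is invertible. So $J\circ M(s)$, followed by the functional of $\pi$, is a non-zero $U_eG$-invariant form $m$ on $I(s)\otimes\nu_e\otimes\overline\pi$. Suppose that $m$ vanishes on good data. We show that $s$ then lies in a fixed countable set.

We use the following observation. Let $\Lambda'\ne0$ be isotropic. Suppose that a non-zero form factors through the quotients of $\rho_1$, $\nu_e$ and $\pi$ by powers of the nilradicals attached to $\Lambda'$, and is equivariant under the centre of $GL(\Lambda')$. This centre has only countably many exponents on those quotients, and the induction contributes $|\cdot|^{s\dim\Lambda'}$. So $s$ lies in a countable set.

Negligible subspaces support no invariant form, by the proof of Lemma 3.2. By Lemma 3.1(1), the other subspaces form one $U_eG$-orbit for each $j$. If $m$ vanishes on the open orbit, its leading transversal symbol is a non-zero form at a point with $j\ge1$. There $\Lambda'Y_{\ell_1-j}$ acts on $\rho_1$ as a unipotent radical, $\Lambda'e_{\ell_1}$ acts on $\nu_e$ only, and $U(\Lambda')\cap G$ acts on $\nu_e\otimes\overline\pi$ only. All three act unipotently on jets. So the observation applies.

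Otherwise Frobenius reciprocity gives a non-zero form on $\rho_1\otimes\pi_2\otimes\nu_e\otimes\overline\pi$, and this form vanishes on $\mathcal K$. Take its Fourier transform along the columns used in the proof of Proposition 3.3, one at a time, letting them act on $\rho_1$ alone. If the transform is supported at the origin, the observation applies to the span of that column. If not, Frobenius reciprocity on the non-zero characters gives a new non-zero form. It still vanishes on $\mathcal K$, since $\mathcal K$ is stable under the mirabolic subgroup. If this continued through all $k$ columns, we would reach a non-zero Whittaker functional on $\rho_1$ vanishing on $\mathcal K$, which is impossible.
\end{proof}

\subsection{A limit of gamma factors}

\begin{prop}
Let $\phi_0$ be a tempered parameter of $G(F_v)$. There is $\epsilon_v$ of absolute value one such that, for every continuous rapidly decreasing function $h$,
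$$\lim_{s\to0^+}\gamma(2s,R\circ\phi_0)\int\frac{h(\phi)}{\gamma(s,\phi\otimes\phi_0)}\,d\mu(\phi)=\epsilon_v\,c_v\,\kappa\,h(\phi_0).$$
The measures on the left have bounded variation near $\phi_0$, and their variation tends to zero away from $\phi_0$.
\end{prop}

\begin{proof}
We work near a parameter $\phi_1$. Let $C$ and $C^+$ be compact forms of its centralizers in the dual group and in the full isometry group. Then $[C^+:C]=\kappa$. The nearby parameters are $\phi_t=\phi_1|\cdot|^t$, with $t$ in the Lie algebra of a maximal torus $T$ of $C$.

The zeros of a tempered gamma factor at $0$ come exactly from the trivial summands. So with $\mathcal M={\rm Hom}(\phi_0,\phi_1)$ we have
$$\gamma(s,\phi_t\otimes\phi_0)=a(s,t)\det(1-e^{-s}e^{-t}\mid\mathcal M),$$
where $a$ is continuous and non-zero near $(0,0)$. For the same reason, the density in (R3) is the Weyl density of $C$ times a continuous function. For generic $t$ we have $S_{\phi_t}=Z_C(T)/T$, and $\phi_t$ determines $t$ up to $N_C(T)/Z_C(T)$. By Weyl's integration formula, $d\mu$ is therefore the image of $c_v|a'(t)|\,dg$. Here $dg$ is the Haar probability measure of $C$ near $1$, and $a'(0)$ is the leading coefficient of $\gamma(s,\Ad\circ\phi_1)$.

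Put $x=e^{-s}$. The function $\det(1-xg\mid\mathcal M)^{-1}$ is positive on $C^+$. By Molien's formula, its integral is the Hilbert series of ${\bf C}[\mathcal M]^{C^+}$. By the first fundamental theorem of invariant theory, this ring is generated by the coordinates of $m^*m$ $(m\in\mathcal M)$. These products lie in the space of self-adjoint endomorphisms of $\phi_0$. The dimension $d$ of that space is the order of vanishing of $\gamma(s,R\circ\phi_0)$ at $0$.

If $\phi_1\not\simeq\phi_0$, every $m^*m$ is singular. The Hilbert series then has a pole of order less than $d$ at $x=1$, so a neighbourhood of $\phi_1$ contributes $o(1)$. At an archimedean place, the constituents of $\phi$ outside a fixed bounded set give only polynomially bounded factors. The same estimate, applied to the other constituents, shows that the whole unbounded region contributes $o(1)$.

If $\phi_1=\phi_0$, the map $m\mapsto m^*m$ is dominant, and the Hilbert series is $(1-x^2)^{-d}$. On the invertible elements this map is a principal bundle for the complexification of $C^+$. So the module of covariants of an irreducible character $\chi$ has rank $\chi(1)$, and
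$$(1-x^2)^d\int_{C^+}\frac{\chi(g)\,dg}{\det(1-xg\mid\mathcal M)}\longrightarrow\chi(1)\qquad(x\to1).$$
Thus these probability measures converge to the Dirac measure at $1$. With the Haar probability measure of $C$, the limit is $\kappa$ times the Dirac measure.

Finally, $\gamma(2s,R\circ\phi_0)\sim a''(1-x^2)^d$, where $a''$ is the leading coefficient of $\gamma(s,R\circ\phi_0)$. Since $a(0,0)=a'(0)a''$, the assertion holds with $\epsilon_v=|a'(0)|/a'(0)$.
\end{proof}

\section{Proof of Theorem 3.5}

The first two assertions are Propositions 5.1 and 5.2. For any tempered $\phi$ put
$$\beta(\phi)=\alpha_\phi(y_s,y')/\Gamma(s,\phi),$$
which is independent of $s$ by Proposition 5.1. Taking $\re s\notin\frac12{\bf Z}$, we see that $\beta$ is continuous and rapidly decreasing. By \eqref{planch}, for $\re s\ll0$,
$$\langle J(M(s)f_s,\Phi),y'\rangle=\int\Gamma(s,\phi)\beta(\phi)\,d\mu(\phi).$$
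The factor $\gamma_S(s+\frac12,\phi\times\rho_1)$ is holomorphic for $\re s<\frac12$, with polynomial growth in $\phi$. So, by Lemma 3.2, the identity extends meromorphically to this half-plane. Its left side is holomorphic at $s=\frac12$, because the inducing data are tempered.

Put $s=\frac12-t$. For a self-dual parameter we have $\gamma(1-t)\gamma(t)=\pm1$, the sign being its determinant at $-1$. Hence
$$\Gamma(\tfrac12-t,\phi)=\frac{\pm1}{\gamma_S(\frac12-t,\rho_1\times\rho_2)}\cdot\frac{\gamma_S(2t,\rho_1,R)}{\gamma_S(t,\phi\times\rho_1)},$$
with a sign independent of $\phi$. As $t\to0^+$, the first factor tends to a number of absolute value one. Applying Proposition 5.3 at each place of $S$, we obtain
$$\langle J(M(\tfrac12)f_{1/2},\Phi),y'\rangle=\epsilon\,\kappa^{|S|}\beta(\rho_{1,S}).$$
This proves Theorem 3.5. Together with Theorems 3.4 and 3.6, it proves Theorem 2.1. \qed

\begin{thebibliography}{GJRS}
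\bibitem[A]{A} J. Arthur, \textit{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[AG]{AG} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \textit{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint, 2024.
\bibitem[At]{At} H. Atobe, \textit{The local theta correspondence and the local Gan-Gross-Prasad conjecture for the symplectic-metaplectic case}, Math. Ann. {\bf 371} (2018).
\bibitem[B1]{B1} R. Beuzart-Plessis, \textit{A local trace formula for the Gan-Gross-Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque {\bf 418} (2020).
\bibitem[B2]{B2} R. Beuzart-Plessis, \textit{Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups}, Invent. Math. {\bf 225} (2021).
\bibitem[B3]{B3} R. Beuzart-Plessis, \textit{The Hiraga-Ichino-Ikeda conjecture on formal degrees for classical groups}, arXiv:2508.08470.
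\bibitem[BLX]{BLX} P. Boisseau, W. Lu and H. Xue, \textit{The global Gan-Gross-Prasad conjecture for Fourier-Jacobi periods on unitary groups III}, arXiv:2601.01738.
\bibitem[BS]{BS} M. Burger and P. Sarnak, \textit{Ramanujan duals II}, Invent. Math. {\bf 106} (1991).
\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \textit{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque {\bf 346} (2012).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \textit{The Shimura-Waldspurger correspondence for $Mp_{2n}$}, Ann. of Math. {\bf 188} (2018).
\bibitem[GS]{GS} W. T. Gan and G. Savin, \textit{Representations of metaplectic groups I}, Compos. Math. {\bf 148} (2012).
\bibitem[GP]{GP} S. Gelbart and I. Piatetski-Shapiro, \textit{Distinguished representations and modular forms of half-integral weight}, Invent. Math. {\bf 59} (1980).
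\bibitem[GJR]{GJR} D. Ginzburg, D. Jiang and S. Rallis, \textit{On the nonvanishing of the central value of the Rankin-Selberg $L$-functions}, J. Amer. Math. Soc. {\bf 17} (2004).
\bibitem[GJRS]{GJRS} D. Ginzburg, D. Jiang, S. Rallis and D. Soudry, \textit{$L$-functions for symplectic groups using Fourier-Jacobi models}, in Arithmetic geometry and automorphic forms, 2011.
\bibitem[GJS]{GJS} D. Ginzburg, D. Jiang and D. Soudry, \textit{On correspondences between certain automorphic forms on $Sp_{4n}$ and $\widetilde{Sp}_{2n}$}, Israel J. Math. {\bf 192} (2012).
\bibitem[GRS1]{GRS1} D. Ginzburg, S. Rallis and D. Soudry, \textit{$L$-functions for symplectic groups}, Bull. Soc. Math. France {\bf 126} (1998).
\bibitem[GRS2]{GRS2} D. Ginzburg, S. Rallis and D. Soudry, \textit{The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[Ha]{Ha} J. Haan, \textit{Fourier-Jacobi periods and the non-tempered Gan-Gross-Prasad conjecture for $Mp_{2n}\times Sp_{2m}$}, arXiv:2201.03270.
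\bibitem[HD]{HD} C. Halleck-Dub\'e, \textit{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda, \textit{Formal degrees and adjoint $\gamma$-factors}, and Correction, J. Amer. Math. Soc. {\bf 21} (2008).
\bibitem[ILM]{ILM} A. Ichino, E. Lapid and Z. Mao, \textit{On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups}, Duke Math. J. {\bf 166} (2017).
\bibitem[J]{J} H. Jacquet, \textit{Distinction by the quasi-split unitary group}, Israel J. Math. {\bf 178} (2010).
\bibitem[JZ]{JZ} D. Jiang and L. Zhang, \textit{Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. {\bf 191} (2020).
\bibitem[Ka]{Ka} E. Kaplan, \textit{Complementary results on the Rankin-Selberg gamma factors of classical groups}, J. Number Theory {\bf 146} (2015).
\bibitem[KK]{KK} H. Katsurada and H. Kawamura, \textit{Ikeda's conjecture on the period of the Duke-Imamo{\=g}lu-Ikeda lift}, Proc. London Math. Soc. {\bf 111} (2015).
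\bibitem[Ke]{Ke} A. Kemarsky, \textit{A note on the Kirillov model for representations of $GL_n({\bf C})$}, C. R. Math. {\bf 353} (2015).
\bibitem[La]{La} E. Lapid, \textit{On the nonnegativity of Rankin-Selberg $L$-functions at the center of symmetry}, Int. Math. Res. Not. (2003).
\bibitem[LM]{LM} E. Lapid and Z. Mao, \textit{Whittaker-Fourier coefficients of cusp forms on $\widetilde{Sp}_n$: reduction to a local statement}, arXiv:1401.0198.
\bibitem[LMM]{LMM} E. Lapid, Z. Mao and K. Morimoto, \textit{Whittaker coefficients of cuspidal representations of symplectic and even orthogonal groups}, arXiv:2612.17567.
\bibitem[Li]{Li} W.-W. Li, \textit{Arthur packets of metaplectic groups}, preprint, 2024.
\bibitem[LS]{LS} Y. Liu and B. Sun, \textit{Uniqueness of Fourier-Jacobi models: the archimedean case}, J. Funct. Anal. {\bf 265} (2013).
\bibitem[Mo]{Mo} C. M{\oe}glin, \textit{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet d'Arthur}, arXiv:0810.3838.
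\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \textit{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[PPSS]{PPSS} B. Paul, A. Pitale, A. Saha and R. Schmidt, \textit{An explicit refined Gan-Gross-Prasad identity for Fourier-Jacobi periods of degree 2 Siegel cusp forms}, arXiv:2608.26007.
\bibitem[Q]{Q} Y. Qiu, \textit{Periods of Saito-Kurokawa representations}, Int. Math. Res. Not. (2014).
\bibitem[So]{So} D. Soudry, \textit{The unramified computation of Rankin-Selberg integrals expressed in terms of Bessel models for split orthogonal groups I}, Israel J. Math. {\bf 222} (2017).
\bibitem[Su]{Su} B. Sun, \textit{Multiplicity one theorems for Fourier-Jacobi models}, Amer. J. Math. {\bf 134} (2012).
\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \textit{Multiplicity one theorems: the Archimedean case}, Ann. of Math. {\bf 175} (2012).
\bibitem[X]{X} H. Xue, \textit{Refined global Gan-Gross-Prasad conjecture for Fourier-Jacobi periods on symplectic groups}, Compos. Math. {\bf 153} (2017).
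\bibitem[Y]{Y} S. Yamana, \textit{Periods of automorphic forms: the trilinear case}, J. Inst. Math. Jussieu {\bf 17} (2018).
\end{thebibliography}
\end{document}
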